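\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\da}{\check{\mathfrak{a}}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}
\title[From $p$-adic to complex unitary representations]{A transfer of unitary representations from $p$-adic to complex groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the spherical principal series of a Chevalley group over
$\C$ and over a $p$-adic field, at real parameters on which every
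coroot is less than $2$. We show that the graded Hecke algebra acts on
the whole complex principal series, and that the invariant pairing
lifts to a perfect Hermitian form with values in that algebra. The
resulting functor takes unitary representations to unitary
representations. For simply-laced groups it is a bijection on
irreducible constituents, and it also reflects unitarity. In this
range, the spherical unitary duals of $E_7(\C)$ and $E_8(\C)$ are
therefore the known $p$-adic ones. A single argument treats all
$K$-types.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The points in Arthur's unitarity conjecture have a striking property:
the same parameter gives a unitary spherical representation over every
local field of characteristic zero. This was proved by Moeglin
\cite{Moeglin} and Miller \cite{Miller}, and Hegde \cite{Hegde} has
given a uniform proof by regularizing Eisenstein series. For Arthur
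packets of real groups in general, see \cite{AIMV}. These points are
finite in number. The question behind the conjecture is how much of
the \emph{rest} of the unitary dual is independent of the field.

Over a $p$-adic field the spherical unitary dual is known, by the work
of Barbasch, Ciubotaru and Moy \cite{BM1,BM2,Bsph,CF4,BC}. Over $\C$ it
is known for classical groups \cite{Bcx} and in rank two \cite{Duflo2};
to our knowledge, no classification exists for $E_8(\C)$. The usual
comparison, by the petite $K$-types of Barbasch and Vogan, examines
finitely many $K$-types and yields \emph{necessary} conditions for
unitarity. The functors of Ciubotaru and Trapa \cite{CT} for classical
real groups also pass from the archimedean side to the $p$-adic side.
The closest result to ours is that of Ciubotaru \cite{Cgen}: for
simply-laced and symplectic groups, the \emph{generic} spherical
unitary dual is the same over $\C$ as over a $p$-adic field.

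We construct a transfer from the $p$-adic side to the complex side. It
exists in all types, and it applies to every constituent of the
principal series, whether or not it is generic or spherical. The
starting observation is that the two intertwining operators in rank one
have the same singularities as long as the parameter is less than $2$
in absolute value. In that range, the divided differences that generate
the graded Hecke algebra are regular on \emph{all} $K$-types of the
complex group.

Several of the ideas are borrowed. Generating a Hecke algebra from
intertwining operators is standard for $p$-adic groups
\cite{Lusztig,Heiermann}. Oda \cite{Oda} has defined functors between
graded Hecke algebras and real groups by other means. The deformation
of signatures in Section \ref{sec:sign} is Vogan's \cite{Vogan}, in the
form used by Barbasch and Moy \cite{BM1}. What we add is the perfect
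Hermitian form of Section \ref{sec:form}, which lets that deformation
run simultaneously over the two fields.

Our result falls short of a determination of the complex spherical
unitary dual. It says nothing about parameters on which some coroot is
at least $2$. In particular it contains neither the theorem of
\cite{Hegde} nor the exclusion of large generic parameters in
\cite{Cgen}.

\subsection{Notation}

\begin{itemize}
\item $G$: a split adjoint semisimple group, with Borel subgroup $B$
and maximal torus $T$.
\item $k$: a non-archimedean local field of characteristic zero.
\item $\da=X^*(T)\otimes\mathbb{R}$, with a Weyl-invariant norm, and
$\da_\C=\da\otimes\C$.
\item $\Delta$, $W$, $w_0$, $\rho$: the simple roots, the Weyl group,
its longest element, and the half-sum of the positive roots.
\item $K$: a maximal compact subgroup of $G(\C)$ in which
$T_c=K\cap T(\C)$ is a maximal torus. The real Lie algebra of $G(\C)$
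is $\mathfrak g$.
\item $\widehat{\mathfrak g}$: the Langlands dual Lie algebra. Its
Cartan subalgebra is $\da_\C$ and its roots are the coroots
$\gamma^\vee$.
\item $X_F(\Lambda)$, for $F=k$ or $\C$: the principal series of $G(F)$
induced from $e^{\langle\Lambda+\rho,H_F(\cdot)\rangle}$, where the
Harish-Chandra map $H_F$ is defined with the normalized absolute value.
\item $L_F(\Lambda)$: the spherical constituent of $X_F(\Lambda)$. Thus
$L_F(\rho)$ is trivial.
\item $X(\mu,\nu)$, for $\mu\in X^*(T)$ and $\nu\in\da$: the principal
series of $G(\C)$ with character $\mu$ on $T_c$, normalized so that
$X(0,\nu)=X_\C(\nu)$.
\item $V_\mu$: the $K$-type with extremal weight $\mu$. The constituent
of $X(\mu,\nu)$ containing it is $\overline X(\mu,\nu)$.
\item The region below the second wall:
\[
\Omega=\{\Lambda\in\da:\ |\langle\Lambda,\gamma^\vee\rangle|<2
\text{ for every root }\gamma\}.
\]
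\end{itemize}

\subsection{Statement of the main theorem}

\begin{thm}\label{thm:main}
Let $\Lambda\in\Omega$. There is an injection $\pi\mapsto\pi^\flat$
from the irreducible constituents of $X_\C(\Lambda)$ to those of
$X_k(\Lambda)$, with the following properties.

(a) It preserves multiplicities, and
$L_\C(\Lambda)^\flat=L_k(\Lambda)$.

(b) If $\pi^\flat$ is unitary, then $\pi$ is unitary.

(c) If $G$ is simply-laced, the map is a bijection, and $\pi$ is
unitary if and only if $\pi^\flat$ is unitary.
\end{thm}

The map is not onto in general. For $G=SO(5)$ and
$\Lambda=(\frac12,\frac12)$, the $p$-adic principal series has four
constituents and the complex one has three. The constant $2$ cannot be
increased in (a) or (c): for $PGL(2)$ and
$\langle\Lambda,\alpha^\vee\rangle=2$, only the complex principal
series is reducible.

\subsection{The unitary dual}

\begin{cor}\label{cor:sph}
For $\Lambda\in\Omega$, if $L_k(\Lambda)$ is unitary, then so is
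$L_\C(\Lambda)$. For simply-laced $G$ the converse holds.
\end{cor}

Together with \cite{BC}, this determines the part of the spherical
unitary dual of $E_7(\C)$ and $E_8(\C)$ that lies in $\Omega$. For
$E_8$, the region meets the strata attached to the orbits $A_1$,
$2A_1$, $3A_1$ and $4A_1$, as well as the generic stratum. There is
also a consequence for arbitrary lowest $K$-types.

\begin{cor}\label{cor:all}
Let $G$ be simply-laced. Let $M$ be the Levi subgroup whose roots are
those orthogonal to $\mu$. Suppose that $\nu\in\da$ satisfies
\[
|\langle\nu,\gamma^\vee\rangle|<
\begin{cases}
2 & \text{if }\langle\mu,\gamma^\vee\rangle=0,\\
1+\frac12|\langle\mu,\gamma^\vee\rangle| & \text{otherwise.}
\end{cases}
\]
Then $\overline X(\mu,\nu)$ is unitary if and only if $\nu$ lies in the
span of the roots of $M$ and the spherical representation of
$M_{\mathrm{ad}}(k)$ with parameter $\nu$ is unitary.
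\end{cor}

\section{The Hecke algebra acts on the complex principal series}

\subsection{The graded Hecke algebra}

Let $R=\C[\da_\C]$. For a simple root $\alpha$, write
\[
s=s_\alpha,\qquad x=\langle\,\cdot\,,\alpha^\vee\rangle\in R,\qquad
\partial p=\frac{p-s(p)}{x}.
\]
The graded Hecke algebra $\HH$ is generated by $R$ and the group
algebra $\C[W]=\bigoplus\C t_w$, subject to
\begin{equation}\label{eq:rel}
p\,t_s=t_s\,s(p)+\partial p\qquad(p\in R).
\end{equation}
The $t_w$ form a basis of $\HH$ as a right $R$-module, and the center
is $R^W$. The algebra has a conjugate-linear anti-involution
\[
t_w^*=t_w^{-1},\qquad p^*=t_{w_0}\,w_0(p^\dagger)\,t_{w_0},
\qquad\text{where }p^\dagger(\Lambda)=\overline{p(-\overline\Lambda)}.
\]
The words \emph{Hermitian} and \emph{unitary} refer to $*$. Forms are
conjugate-linear in the first variable, and $M^h$ denotes the Hermitian
dual of $M$. Put
\[
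I(\Lambda)=\HH\otimes_R\C_\Lambda .
\]

We use the following theorem of Lusztig and Barbasch--Moy
\cite{Lusztig,BM1,BM2}. For real $\Lambda$, the constituents of
$X_k(\Lambda)$ correspond bijectively to those of $I(\Lambda)$. The
correspondence preserves multiplicities and unitarity, and
$L_k(\Lambda)$ corresponds to the constituent with a $W$-fixed vector.
From now on we work with $\HH$ in place of $G(k)$.

Let $R'$ and $\HH'$ be obtained by inverting the central elements
\[
\prod_{\gamma}\bigl(j-\langle\,\cdot\,,\gamma^\vee\rangle\bigr),
\qquad j=2,3,4,\dots,
\]
where the product runs over all roots. A finite-dimensional
$\HH$-module with central character in $\Omega$ is an $\HH'$-module.

\subsection{Intertwining operators}

All the $X_\C(\Lambda)$ are realized on the space $\mathcal C$ of
$K$-finite functions on $T_c\backslash K$. The action of $\mathfrak g$
is polynomial in $\Lambda$. Hence
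\[
\X=\mathcal C\otimes R'
\]
is a $(\mathfrak g,K)$-module. Let
$A(w,\Lambda):X_\C(\Lambda)\to X_\C(w\Lambda)$ be the intertwining
operator that fixes the spherical vector. It is rational in $\Lambda$,
and
\[
A(ww',\Lambda)=A(w,w'\Lambda)A(w',\Lambda).
\]

For a simple root $\alpha$, decompose
$\mathcal C=\bigoplus_{m\ge0}\mathcal C_{\alpha,m}$. Here
$\mathcal C_{\alpha,m}$ consists of the functions that generate
representations of dimension $2m+1$ under left translation by the root
subgroup of $K$ attached to $\alpha$. The decomposition is orthogonal.
By the calculation for $SL(2,\C)$ \cite{Duflo1}, the operator
$A(s,\Lambda)$ acts on $\mathcal C_{\alpha,m}$ by
$a_m(\langle\Lambda,\alpha^\vee\rangle)$, where
\begin{equation}\label{eq:am}
a_m(x)=\prod_{j=1}^m\frac{j-x}{j+x}.
\end{equation}
For a rational section $f$, define
\[
(\tau_wf)(w\Lambda)=A(w,\Lambda)f(\Lambda).
\]
The $\tau_w$ form an action of $W$ that commutes with
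$(\mathfrak g,K)$, and $\tau_w(pf)=w(p)\tau_wf$.

\begin{prop}\label{prop:action}
The formulas
\begin{equation}\label{eq:ts}
f\cdot p=pf,\qquad f\cdot t_s=\frac{f-(1-x)\tau_sf}{x}
\end{equation}
make $\X$ a right $\HH'$-module. The action commutes with
$(\mathfrak g,K)$.
\end{prop}

\begin{proof}
The assignment $t_s\mapsto s+x^{-1}(1-s)$ is the standard embedding of
$\HH$ in $\operatorname{Frac}(R)\rtimes W$ \cite{Lusztig}. Through the
$\tau_w$, it gives a left action of $\HH$ on rational sections. Relation
\eqref{eq:rel} shows that $\HH$ has an anti-automorphism fixing $R$ and
each $t_s$. This converts the left action into the right action
\eqref{eq:ts}.

It remains to show that $\X$ is stable. For
$f\in\mathcal C_{\alpha,m}\otimes R'$, we have
\[
\bigl(f-(1-x)\tau_sf\bigr)(\Lambda)=f(\Lambda)-u_m(x)f(s\Lambda),
\qquad u_m(x)=(1-x)a_m(-x).
\]
The factor $1-x$ removes the pole at $x=1$, so $u_m(x)\in R'$. Since
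$u_m(0)=1$, the expression vanishes on the hyperplane $x=0$. It is
therefore divisible by $x$.
\end{proof}

\subsection{The functor}

For a finite-dimensional $\HH'$-module $M$, define
\[
\Phi(M)=\X\otimes_{\HH'}M .
\]
This is an admissible $(\mathfrak g,K)$-module. For $\Lambda\in\Omega$,
\begin{equation}\label{eq:ps}
\Phi(I(\Lambda))=\X\otimes_{R'}\C_\Lambda=X_\C(\Lambda).
\end{equation}
The $K$-fixed part of $\X$ is $R'\cdot1$, and $1\cdot t_s=1$. Hence
\begin{equation}\label{eq:sph}
\Phi(M)^K\simeq M^W .
\end{equation}
For $\xi=\langle\Lambda,\alpha^\vee\rangle\ne-1$, there is a
homomorphism
\[
r_\alpha:I(\Lambda)\to I(s\Lambda),\qquad
1\otimes1\mapsto\frac{1+\xi t_s}{1+\xi}\otimes1 .
\]
Multiply \eqref{eq:ts} by $x$ and evaluate at $s\Lambda$, where
$x=-\xi$. The result is
\begin{equation}\label{eq:int}
\Phi(r_\alpha)=A(s,\Lambda).
\end{equation}

\section{A Hermitian form with values in the Hecke algebra}\label{sec:form}

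We call a right $\HH'$-module $N$ \emph{perfect} if it is finitely
generated and projective, and is equipped with a form
$N\times N\to\HH'$ such that
\[
(fa,gb)=a^*(f,g)\,b,\qquad(g,f)=(f,g)^*,
\]
and such that $f\mapsto(f,\cdot)$ is a bijection from $N$ onto
$\Hom_{\HH'}(N,\HH')$.

\begin{example}\label{ex:W}
Let $e_\sigma\in\C[W]$ be the central idempotent of an irreducible
representation $\sigma$. Then $e_\sigma\HH'$ is perfect for the form
$(a,b)=a^*b$, and $e_\sigma\HH'\otimes_{\HH'}M=e_\sigma M$.
\end{example}

We shall show that each $K$-isotypic component $\X_V$ of $\X$ is
perfect. This puts $K$-types and $W$-types on the same footing.

\subsection{The coefficient of the identity}

Define $\epsilon:\HH'\to R'$ by $\epsilon(\sum t_wp_w)=p_1$.

\begin{prop}\label{prop:eps}
For $h\in\HH'$ and $p\in R'$,
\[
\epsilon(p^*h)=p^\dagger\epsilon(h),\qquad
\epsilon(h^*)=\epsilon(h)^\dagger,\qquad
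\epsilon(ht_s)=s\bigl(\epsilon(t_sh)\bigr)+\partial\epsilon(h).
\]
The map $h\mapsto\epsilon(h\,\cdot\,)$ is an isomorphism
$\HH'\to\Hom_{R'}(\HH',R')$ of right $\HH'$-modules.
\end{prop}

\begin{proof}
By \eqref{eq:rel}, $q\,t_u$ is $t_u\,u^{-1}(q)$ plus terms $t_{u'}q'$
with $u'$ shorter than $u$. Now $p^*t_w=t_{w_0}\,q\,t_{w_0w}$ with
$q=w_0(p^\dagger)$. So $\epsilon(p^*t_w)$ is the coefficient of
$t_{w_0}$ in $q\,t_{w_0w}$. It equals $p^\dagger$ if $w=1$, and is zero
otherwise. This gives the first two identities. The third follows from
\[
\Bigl(\sum t_wp_w\Bigr)t_s=\sum\bigl(t_{ws}\,s(p_w)+t_w\,\partial p_w\bigr).
\]
Finally, every $h$ is uniquely of the form $\sum p_w^*t_w^{-1}$, and
then $\epsilon(ht_w)=p_w^\dagger$.
\end{proof}

\subsection{Lifting the invariant pairing}

For $f,g\in\X$, put
\[
\langle f,g\rangle(\Lambda)=
\int_K\overline{f(-\overline\Lambda;\kappa)}\,g(\Lambda;\kappa)\,d\kappa .
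\]
This is the usual $(\mathfrak g,K)$-invariant pairing. It takes values
in $R'$, and
\[
\langle fp,gq\rangle=p^\dagger\langle f,g\rangle q,\qquad
\langle g,f\rangle=\langle f,g\rangle^\dagger .
\]
Since $a_m(x)a_m(-x)=1$, we also have
$s\langle\tau_sf,g\rangle=\langle f,\tau_sg\rangle$. Using
$x^\dagger=-x$, we obtain
\begin{align*}
\langle f,gt_s\rangle&=x^{-1}\bigl(\langle f,g\rangle-(1-x)\langle f,\tau_sg\rangle\bigr),\\
s\langle ft_s,g\rangle&=x^{-1}\bigl(s\langle f,g\rangle-(1-x)\langle f,\tau_sg\rangle\bigr).
\end{align*}
Subtracting,
\begin{equation}\label{eq:key}
\langle f,gt_s\rangle=s\langle ft_s,g\rangle+\partial\langle f,g\rangle .
\end{equation}
This has the same shape as the third identity in Proposition
\ref{prop:eps}.

\begin{thm}\label{thm:perfect}
The form
\[
(f,g)=\sum_{w\in W}t_w\,\langle ft_w,g\rangle\in\HH'
\]
is $(\mathfrak g,K)$-invariant, and it makes every $\X_V$ a perfect
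module.
\end{thm}

\begin{proof}
Invariance is inherited from $\langle\cdot,\cdot\rangle$. By
Proposition \ref{prop:eps}, $(f,g)$ is the unique element of $\HH'$
with
\[
\epsilon\bigl(a^*(f,g)\bigr)=\langle fa,g\rangle\qquad
\text{for all }a\in\HH'.
\]
Hence $(fa,g)=a^*(f,g)$ and $(f,gp)=(f,g)p$. By \eqref{eq:key} and
Proposition \ref{prop:eps}, the elements $(f,gt_s)$ and $(f,g)t_s$ have
the same image under $\epsilon$. Replacing $f$ by $fa$ shows that they
are equal. The two sesquilinear forms $(f,g)$ and $(g,f)^*$ have the
same image under $\epsilon$, so they are equal for the same reason.

The module $N=\X_V$ is free of finite rank over $R'$. The last
assertion of Proposition \ref{prop:eps} gives
\[
\Ext^i_{\HH'}(N,\HH')\simeq\Ext^i_{R'}(N,R')\qquad(i\ge0).
\]
For $i=0$, this isomorphism sends $(f,\cdot)$ to
$\langle f,\cdot\rangle$. An orthonormal basis of constant sections
shows that $f\mapsto\langle f,\cdot\rangle$ is bijective. Thus
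$f\mapsto(f,\cdot)$ is bijective.

For $i>0$, the groups vanish. The algebra $\HH$ has a filtration whose
associated graded algebra is $R\rtimes W$. So $\HH$ and its
localization $\HH'$ are Noetherian of finite global dimension. A
finitely generated module of projective dimension $d>0$ has
$\Ext^d(\,\cdot\,,\HH')\ne0$. Hence $N$ is projective.
\end{proof}

\subsection{Transport of forms}

Let $N$ be perfect, and write $N\otimes M$ for $N\otimes_{\HH'}M$. An
invariant pairing $\beta$ between two $\HH'$-modules gives a pairing
\[
\beta_N(f\otimes u,\,g\otimes v)=\beta\bigl(u,(f,g)v\bigr).
\]
It is Hermitian if $\beta$ is. When $N=\X$, we denote it by
$\Phi(\beta)$; it is $(\mathfrak g,K)$-invariant.

\begin{prop}\label{prop:dual}
The functor $M\mapsto N\otimes M$ is exact, and
$N\otimes M^h\simeq(N\otimes M)^h$. In particular, $\Phi$ is exact and
commutes with Hermitian duals.
\end{prop}

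\begin{proof}
Exactness holds because $N$ is projective. Since $N$ is perfect, there
are $e_i,e_i'\in N$ with $g=\sum_ie_i(e_i',g)$ for all $g$. Let $\beta$
be a nondegenerate pairing, and suppose that $\sum_jg_j\otimes v_j$ is
in the right kernel of $\beta_N$. Then $\sum_j(f,g_j)v_j=0$ for all
$f$. Therefore
\[
\sum_jg_j\otimes v_j=\sum_ie_i\otimes\sum_j(e_i',g_j)v_j=0 .
\]
The left kernel vanishes by symmetry. Apply this to the pairing between
$M$ and $M^h$.
\end{proof}

\section{Signatures and tempered modules}\label{sec:sign}

\subsection{The classification package}

We recall the facts about $\HH$ that we need. All central characters
are real.

\smallskip
(H1) \cite{Evens} Let $P\subset\Delta$. Let $Y$ be a simple tempered
module for the graded Hecke algebra of the root system spanned by $P$.
Let $\nu\in\da$ vanish on the coroots of $P$ and be positive on the
other simple coroots. The induced module $S(P,Y,\nu)$ has a unique
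simple quotient $L(P,Y,\nu)$, which occurs once. Its other composition
factors have $\|\nu'\|<\|\nu\|$. Every simple module is uniquely of the
form $L(P,Y,\nu)$.

\smallskip
(H2) \cite{BM1,BM2} If $L(P,Y,\nu)$ is Hermitian, so is $L(P,Y,t\nu)$
for every $t>0$. The module $S(P,Y,0)$, induced in the same way with
$\nu=0$, is a direct sum of simple tempered modules.

\smallskip
(H3) \cite{KL,Lusztig3} To each nilpotent orbit in
$\widehat{\mathfrak g}$, with triple $\{e,h,f\}$, is attached a
semisimple module $M(e)$ with central character $h/2$. The simple
tempered modules are the simple summands of the $M(e)$. The module
$M(e)$ is simple if the centralizer of $e$ in the adjoint group is
connected. If $e$ is regular in a Levi subalgebra, then $M(e)$ is
induced from the Steinberg module of that Levi.

\smallskip
(H4) \cite{BM1} The simple tempered modules are unitary, and their
$W$-characters are linearly independent.

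\smallskip
Let $\chi$ be the central character of $Y$. It lies in the span of $P$,
and $S(P,Y,\nu)$ has central character $\chi+\nu$. Thus
\begin{equation}\label{eq:norm}
\|\chi+\nu\|^2=\|\chi\|^2+\|\nu\|^2 .
\end{equation}
By (H3), $\chi$ takes finitely many values, and $-\chi\in W_P\chi$. So
$\chi-\nu$ is conjugate to $-(\chi+\nu)$. Since $\Omega$ is convex and
stable under $W$ and $-1$,
\begin{equation}\label{eq:convex}
\chi+\nu\in\Omega\quad\Longrightarrow\quad\chi+t\nu\in\Omega
\quad(0\le t\le1).
\end{equation}

\subsection{Jantzen filtrations}

The \emph{signature} $\sgn$ of a Hermitian form is its number of
positive eigenvalues minus its number of negative ones.

Let $M_t$ be an analytic family of finite-dimensional $\HH'$-modules,
for $t$ in a real interval. Let $\beta_t$ be an analytic family of
invariant Hermitian forms. At a point $t_0$, the Jantzen filtration has
layers $M^n$ with nondegenerate forms $\beta^n$. For small $\delta>0$
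we have \cite{Vogan}
\begin{equation}\label{eq:jantzen}
\sgn\beta_{t_0\pm\delta}=\sum_{n\ge0}(\pm1)^n\sgn\beta^n .
\end{equation}

\begin{prop}\label{prop:jantzen}
If $N$ is perfect, the spaces $N\otimes M_t$ form a vector bundle. The
Jantzen layers of $(\beta_t)_N$ at $t_0$ are the spaces $N\otimes M^n$
with the forms $(\beta^n)_N$.
\end{prop}

\begin{proof}
The first statement holds because $N$ is a summand of a free module.
Let $\mathbf M$ be the module of germs of sections at $t_0$, and put
$z=t-t_0$. The form is a homomorphism $\mathbf M\to\mathbf M^h$. The
$n$-th step of the filtration is the image in $\mathbf M/z\mathbf M$ of
\[
\ker\bigl(\mathbf M\to\mathbf M^h/z^n\mathbf M^h\bigr),
\]
and it carries the value of $z^{-n}\beta$ at $z=0$. Tensoring with $N$
is exact and commutes with $z$. By Proposition \ref{prop:dual}, applied
fiber by fiber, it takes $\mathbf M^h$ to $(N\otimes\mathbf M)^h$. It
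therefore preserves each of these constructions.
\end{proof}

\subsection{Reduction to tempered modules}

Let $\mathcal T$ be the finite set of simple tempered modules with
central character in $\Omega$. Give each $Y\in\mathcal T$ a positive
definite invariant form $\beta^Y$. The point of the next proposition is
that its coefficients do not depend on $N$.

\begin{prop}\label{prop:reduce}
Let $L$ be a simple module with central character in $\Omega$, and let
$\beta$ be a nonzero invariant Hermitian form on it. There are integers
$a_Y$ and $b_Y$ such that, for every perfect $N$,
\[
\sgn\beta_N=\sum_{Y\in\mathcal T}a_Y\sgn(\beta^Y)_N,\qquad
\dim(N\otimes L)=\sum_{Y\in\mathcal T}b_Y\dim(N\otimes Y).
\]
\end{prop}

\begin{proof}
\emph{Dimensions.} By (H1), the class of $L$ in the Grothendieck group
is an integral combination of standard modules with the same central
character. By \eqref{eq:convex} and Proposition \ref{prop:jantzen},
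\[
\dim\bigl(N\otimes S(P,Y,\nu)\bigr)=\dim\bigl(N\otimes S(P,Y,0)\bigr).
\]
Now apply (H2).

\emph{Modules that are not simple.} Let $M$ have a nondegenerate
invariant form, and let $M_0$ be a simple submodule. Either $M_0$
splits off orthogonally, or it is isotropic. In the second case, pass
to $M_0^\perp/M_0$. Proposition \ref{prop:dual} shows that
$N\otimes M_0^\perp=(N\otimes M_0)^\perp$, so the signature on
$N\otimes M$ is unchanged. Repeating this expresses the signature on
$N\otimes M$ as a sum over certain Hermitian composition factors of
$M$. The factors and their forms do not depend on $N$.

\emph{Signatures.} Write $L=L(P,Y,\nu)$, and argue by downward
induction on $\|\chi\|$. There is nothing to prove if $\nu=0$.
Otherwise put $S_t=S(P,Y,t\nu)$ for $0\le t\le1$. These are
$\HH'$-modules by \eqref{eq:convex}.

The invariant Hermitian forms on $S_t$ are the solutions of a real
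linear system that is polynomial in $t$. By (H2), the system has a
nonzero solution for every $t>0$. So it has a polynomial solution
$\beta_t$. After removing common factors, $\beta_t\ne0$ for every real
$t$. For $t>0$, the quotient of $S_t$ by the radical is its own
Hermitian dual. Its unique simple quotient $L(P,Y,t\nu)$ is therefore
also a submodule, and it occurs only once. Hence this quotient is
$L(P,Y,t\nu)$. We may assume that $\beta_1$ induces $\beta$.

The rank of $\beta_t$ drops at finitely many points. Let $\beta^n_t$
denote the forms on the Jantzen layers at $t$. Formula
\eqref{eq:jantzen} and Proposition \ref{prop:jantzen} give
\[
\sgn\beta_N=\sum_{n\ge0}\sgn(\beta_0^n)_N
+2\sum_{0<t<1}\ \sum_{n\text{ odd}}\sgn(\beta_t^n)_N
-\sum_{n\ge1}(-1)^n\sgn(\beta_1^n)_N .
\]
The composition factors in the first sum are tempered. Those in the
other two sums are composition factors of $S_t$ other than its
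Langlands quotient. They have $\|\chi'\|>\|\chi\|$, by (H1) and
\eqref{eq:norm}, so the inductive hypothesis applies to them.
\end{proof}

\section{Transfer of unitarity}

We use the following facts about complex groups, due to Zhelobenko
\cite{Duflo1}.

\smallskip
(Z1) The $K$-type $V_\mu$ occurs once in $X(\mu,\nu)$, and the other
$K$-types have longer extremal weights. If $\nu$ is dominant, $V_\mu$
generates $X(\mu,\nu)$.

\smallskip
(Z2) The module $\overline X(\mu,\nu)$ determines the $W$-orbit of
$(\mu,\nu)$, and is determined by it. It is Hermitian if and only if
$(\mu,-\nu)$ lies in this orbit.

\smallskip
(Z3) The rank-one intertwining operator attached to $\gamma$ gives an
isomorphism of principal series unless
$|\langle\nu,\gamma^\vee\rangle|-\frac12|\langle\mu,\gamma^\vee\rangle|$
is a positive integer.

\subsection{The tempered modules in $\Omega$}

\begin{prop}\label{prop:orbits}
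If $h/2\in\Omega$, then $e$ is regular in a Levi subalgebra of type
$rA_1$, for some $r\ge0$. If $G$ is simply-laced, $M(e)$ is simple.
\end{prop}

\begin{proof}
By the Bala--Carter theorem, $e$ is distinguished, and hence even, in
the derived algebra $\mathfrak l$ of a Levi subalgebra. The eigenvalues
of $h$ are less than $4$, so
$\mathfrak l=\mathfrak l_{-2}\oplus\mathfrak l_0\oplus\mathfrak l_2$.
The centralizer of $e$ in $\mathfrak l$ is then $\mathfrak l_2$, which
is abelian. So $e$ is regular in $\mathfrak l$ \cite{Kurtzke}. It
follows that every positive root of $\mathfrak l$ has height one.

In simply-laced types, orbits of type $rA_1$ have connected
centralizers in the adjoint group \cite[\S6.1 and \S8.4]{CM}. The
second statement follows from (H3).
\end{proof}

Let $J\subset\Delta$ be a set of pairwise orthogonal simple roots, and
put
\[
\mu_J=\sum_{\alpha\in J}\alpha .
\]
This is the element $h$ of the corresponding orbit. For $\nu$
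orthogonal to $J$, let $S_J(\nu)$ be induced from the Steinberg module
of $J$ twisted by $\nu$. It embeds in $I(\mu_J/2+\nu)$ as the submodule
generated by $\prod_{\alpha\in J}(1-t_{s_\alpha})\otimes1$. In other
words,
\begin{equation}\label{eq:SJ}
S_J(\nu)=\bigcap_{\alpha\in J}\ker r_\alpha\subset I(\mu_J/2+\nu).
\end{equation}

\begin{prop}\label{prop:standard}
If $\mu_J/2+\nu\in\Omega$, then $\Phi(S_J(\nu))\simeq X(\mu_J,\nu)$.
\end{prop}

\begin{proof}
By \eqref{eq:int}, \eqref{eq:SJ} and exactness, the left side is the
intersection of the kernels of the operators
$A(s_\alpha,\mu_J/2+\nu)$, for $\alpha\in J$. For $SL(2,\C)$, the
kernel at $x=1$ is the principal series $X(\alpha,0)$. Now use
induction in stages through the Levi subgroup attached to $J$.
\end{proof}

\begin{prop}\label{prop:positive}
For every $Y\in\mathcal T$, the form $\Phi(\beta^Y)$ is positive
definite.
\end{prop}

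\begin{proof}
By Proposition \ref{prop:orbits} and (H3), $Y$ is a summand of some
$S_J(0)$. Put $\Lambda_t=t\mu_J/2$ for $0\le t\le1$. The formula
\[
(a\otimes1,\,b\otimes1)\mapsto\epsilon(a^*b)(\Lambda_t)
\]
defines an invariant pairing between $I(-\Lambda_t)$ and
$I(\Lambda_t)$, for which the vectors $t_w\otimes1$ are orthonormal.
Since $\epsilon((f,g))=\langle f,g\rangle$, the functor $\Phi$ turns it
into integration over $K$.

Compose this pairing with
$\prod_{\alpha\in J}r_\alpha:I(\Lambda_t)\to I(-\Lambda_t)$. We obtain
a Hermitian form $\beta_t$ on $I(\Lambda_t)$, whose eigenvalues are
powers of $(1-t)/(1+t)$. The root subgroups for $\alpha\in J$ commute.
So, by \eqref{eq:am} and \eqref{eq:int}, the eigenvalues of
$\Phi(\beta_t)$ are products
\[
\prod_{\alpha\in J}a_{m_\alpha}(t).
\]
Both forms are thus positive definite for $0\le t<1$.

By \eqref{eq:jantzen} and Proposition \ref{prop:jantzen}, both
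$(-1)^n\beta_1^n$ and its image under $\Phi$ are positive definite, on
every Jantzen layer at $t=1$. The layer with $n=|J|$ is $S_J(0)$, by
\eqref{eq:SJ}. Restricting to the summand $Y$ proves the claim.
\end{proof}

\subsection{The images of simple modules}

Let $L=L(P,Y,\nu)$ have central character in $\Omega$. By
\eqref{eq:convex}, Proposition \ref{prop:orbits} applies to $Y$ in the
root system spanned by $P$. So $Y$ has central character $\mu_J/2$ for
some set $J\subset P$ of orthogonal simple roots. Moreover $S_J(\nu)$
is a direct sum of the modules $S(P,Y',\nu)$, where $Y'$ runs over the
simple tempered modules with this central character.

\begin{prop}\label{prop:simple}
The module $\Phi(L)$ is either zero or $\overline X(\mu_J,\nu)$. For
fixed $P$, $J$ and $\nu$, it is nonzero for exactly one $Y$. Simple
modules with isomorphic nonzero images are isomorphic. If $G$ is
simply-laced, $\Phi(L)$ is never zero.
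\end{prop}

\begin{proof}
Write $\mu=\mu_J$. Since $\nu$ is dominant, (Z1) shows that
$X(\mu,\nu)$ is indecomposable. By Proposition \ref{prop:standard},
exactly one summand $S(P,Y,\nu)$ of $S_J(\nu)$ has a nonzero image, and
that image is $X(\mu,\nu)$. For the other summands, $\Phi(L)=0$. In
simply-laced types there is only one summand, by Proposition
\ref{prop:orbits}.

Consider the surviving summand. Its composition factors $L'\ne L$ have
$\|\mu'\|>\|\mu\|$, by (H1) and \eqref{eq:norm}. Each $\Phi(L')$ is a
quotient of $X(\mu',\nu')$, and so does not contain $V_\mu$. Hence
$\Phi(L)$ contains $V_\mu$, and is generated by it.

The same reasoning applies to $L^h$. The module
$\Phi(L^h)\simeq\Phi(L)^h$ has the same $K$-types as $\Phi(L)$, so it
too is generated by $V_\mu$. By duality, every nonzero submodule of
$\Phi(L)$ contains $V_\mu$. Thus $\Phi(L)$ is irreducible, and equals
$\overline X(\mu,\nu)$.

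Finally, by (Z2), this representation determines the dominant element
$\nu$, hence $P$, and the $W_P$-orbit of $\mu$. These determine the
surviving $Y$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply $\Phi$ to a composition series of $I(\Lambda)$. By \eqref{eq:ps}
and Propositions \ref{prop:dual} and \ref{prop:simple}, every
constituent $\pi$ of $X_\C(\Lambda)$ is $\Phi(L)$ for a unique
constituent $L$ of $I(\Lambda)$, and the two multiplicities agree. Let
$\pi^\flat$ be the representation of $G(k)$ corresponding to $L$. With
\eqref{eq:sph}, this proves (a). Proposition \ref{prop:simple} also
gives the bijectivity in (c).

Suppose that $L$ has a nonzero invariant Hermitian form $\beta$, and
let $a_Y$, $b_Y$ be as in Proposition \ref{prop:reduce}. Taking
$N=e_\sigma\HH'$ (Example \ref{ex:W}), we get
\[
\sgn\bigl(\beta|_{e_\sigma L}\bigr)=\sum_Ya_Y\dim e_\sigma Y,\qquad
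\dim e_\sigma L=\sum_Yb_Y\dim e_\sigma Y .
\]
So (H4) gives
\begin{equation}\label{eq:padic}
\beta\text{ is positive definite}\iff a_Y=b_Y
\text{ for all }Y\in\mathcal T .
\end{equation}
Now take $N=\X_V$, which is perfect by Theorem \ref{thm:perfect}. By
Proposition \ref{prop:positive}, the signature of $\Phi(\beta)$ on the
$V$-isotypic component $\Phi(L)_V$, and the dimension of that
component, are
\[
\sum_Ya_Y\dim\Phi(Y)_V\qquad\text{and}\qquad\sum_Yb_Y\dim\Phi(Y)_V .
\]
By Proposition \ref{prop:simple}, the nonzero $\Phi(Y)$ are modules
$\overline X(\mu,0)$ with pairwise non-conjugate $\mu$. Their
$K$-characters are linearly independent, by (Z1). Therefore
\begin{equation}\label{eq:complex}
\Phi(\beta)\text{ is positive definite}\iff a_Y=b_Y
\text{ whenever }\Phi(Y)\ne0 .
\end{equation}
Comparing \eqref{eq:padic} with \eqref{eq:complex} proves (b).

Let $G$ be simply-laced, and suppose that $\pi=\Phi(L)$ is unitary.
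Then $\Phi(L^h)\simeq\Phi(L)$, so $L$ is Hermitian by Proposition
\ref{prop:simple}. Choose a nonzero form $\beta$ on $L$. The form
$\Phi(\beta)$ is nondegenerate and $\pi$ is irreducible, so we may take
the sign of $\beta$ to make $\Phi(\beta)$ positive definite. No
$\Phi(Y)$ vanishes. Hence \eqref{eq:complex} and \eqref{eq:padic} show
that $\beta$ is positive definite. This proves (c).
\end{proof}

Corollary \ref{cor:sph} is the spherical case of the theorem.

\begin{proof}[Proof of Corollary \ref{cor:all}]
The stabilizer of $\mu$ in $W$ is the Weyl group $W_M$. By (Z2), either
condition in the corollary implies that $w\nu=-\nu$ for some $w\in W_M$.
We may therefore assume this. Then $\nu$ lies in the span of the roots
of $M$, and the spherical representation $L_\C^M(\nu)$ of $M(\C)$ is
Hermitian.

Choose a parabolic subgroup with Levi factor $M$. Inside it, choose a
Borel subgroup for which $\nu$ is dominant on the roots of $M$. From
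this Borel subgroup we can reach one for which $\nu$ is dominant by
crossing only walls of roots outside $M$. By (Z3) and the hypothesis,
these crossings are isomorphisms. So the principal series is generated
by $V_\mu$, and so is its quotient
\[
\operatorname{Ind}\bigl(\mu\otimes L^M_\C(\nu)\bigr).
\]
This quotient carries the nondegenerate form induced from
$L^M_\C(\nu)$. A proper submodule is orthogonal to $V_\mu$, and hence
to everything. So the quotient is irreducible and equals
$\overline X(\mu,\nu)$. The induced form is definite exactly when the
form on $L^M_\C(\nu)$ is. Now apply Corollary \ref{cor:sph} to
$M_{\mathrm{ad}}$.
\end{proof}

\begin{rem}
Statement \eqref{eq:complex} holds in every type. So for groups that
are not simply-laced as well, the unitarity of a constituent of
$X_\C(\Lambda)$, with $\Lambda\in\Omega$, is decided exactly by a
signature computation in $\HH$.
\end{rem}

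\end{document}
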